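\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\def\mi{{\rm i}}
\def\e{{\rm e}}
\def\tr{\operatorname{tr}}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{spec}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\fM{\mathfrak{M}}
\def\fS{\mathfrak{S}}

\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title{Singular semiclassical measures for quantum cat maps\\ of minimal periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we determine all the semiclassical measures of a quantum cat map
along the values of Planck's constant for which its quantum period is minimal.
They are the invariant measures that satisfy a family of linear inequalities,
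given by the spectra of explicit Harper-type operators. We exhibit among them a
Bernoulli measure that is singular with respect to Lebesgue measure, and we
prove that the generic one is ergodic and singular continuous. This answers a
question of Faure and Nonnenmacher, and shows that a semiclassical measure of a
cat map need not have a Lebesgue component. The eigenstates are extracted from
products of independent blocks, each of which governs the observables over its
own time interval. We also show that, for almost every limiting value of the
Ehrenfest time modulo one, the semiclassical measures are exactly the invariant
measures whose Lebesgue component has weight at least $1/2$.
\end{abstract}

\section{Introduction}

A basic problem of quantum chaos is to decide which invariant measures of a
chaotic system are semiclassical limits of its eigenstates. By the Schnirelman
theorem \cite{Sch,BDB}, almost all eigenstates converge to the Liouville
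measure, so the problem concerns rare sequences. For the quantized hyperbolic
automorphisms of the two-torus, or cat maps, such sequences were discovered by
Faure, Nonnenmacher and De Bi\`evre \cite{FND}. Their limits are
$\beta\delta_{\mathcal P}+(1-\beta)dx$, where $\mathcal P$ is any periodic orbit
and $0\le\beta\le 1/2$. Faure and Nonnenmacher deduced that $\frac12(\nu+dx)$ is
a limit for every invariant probability measure $\nu$. They left open the
determination of the set of limits, and asked whether it can contain a singular
continuous measure \cite[Section 5.1]{FN}. To our knowledge, no limit of any
other form has since been found for these maps. For Anosov geodesic flows,
Dyatlov has conjectured that every semiclassical measure has a nonzero Liouville
component, a property shared by all these examples \cite[Section 4.1]{Dy}. Here
we find all the limits along the values of $\hbar$ used in \cite{FND}. Most of
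them are singular continuous, so the analogue of that conjecture fails for cat
maps.

The argument rests on three observations, which we outline before stating the
results. The notation is explained in Section~\ref{s:torus}.

Let $M\in{\rm SL}(2,\Z)$ have eigenvalues $\Lambda^{\pm1}$, with
$|\Lambda|=\e^\lambda>1$, and let $\hat M$ be its quantization on the
$N$-dimensional space $\cH_N$, where $2\pi\hbar N=1$. We write $\fM$ for the set
of $M$-invariant probability measures on $\T=\R^2/\Z^2$, and
$T=\lambda^{-1}\log N$ for the Ehrenfest time. Let $W(k)$ be the quantization of
the Fourier mode $e_k(x)=\e^{2\pi\mi x\wedge k}$, $k\in\Z^2$.

The first observation concerns two families of observables separated by one
Ehrenfest time. Choose integers $n=T+\cO(1)$ and suppose that
$\Lambda^n/N\to c\ne0$. In the limit, $u_k=W(k)$ and $v_l=W(M^nl)$ become two
unitary representations of $\Z^2$ such that
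\begin{equation}\label{e:pair}
u_kv_l=e_k(z_l)\,v_lu_k,\qquad z_l=c\,l_+\bmod\Z^2,
\end{equation}
where $l_+$ is the unstable component of $l$. We call any two unitary
representations of $\Z^2$ satisfying \eqref{e:pair} a \emph{$c$-pair}. Two
probability measures $\mu_1,\mu_2$ on $\T$ are \emph{$c$-conjugate} if there are
a $c$-pair and a unit vector $\xi$ with
\begin{equation}\label{e:conj}
\mu_1(e_k)=\langle\xi|u_k|\xi\rangle,\qquad
\mu_2(e_k)=\langle\xi|v_k|\xi\rangle\qquad(k\in\Z^2).
\end{equation}
They are thus related like the position and momentum distributions of a single
state. An eigenstate gives the same expectations to both families, so its limit
measure is conjugate to itself.

The simplest $c$-pair acts on $\ell^2(\Z^2)$ by
\begin{equation}\label{e:standard}
(U_kb)_l=e_k(z_l)\,b_l,\qquad (V_kb)_l=b_{l-k}.
\end{equation}
With two real trigonometric polynomials $f$ and $g=\sum g_ke_k$ it associates
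the bounded self-adjoint operator of Harper type
$$
\big(H_c(f,g)\,b\big)_l=f(z_l)\,b_l+\sum_k g_k\,b_{l-k}.
$$

The second observation is that a conjugate pair of invariant measures can be
imitated, during a time $L$, by a state of \eqref{e:standard} supported in a box
of area $\cO(\e^{\lambda L})$. When the points $z_l$ are homoclinic to the
origin, such blocks can be placed one after another in time with little
interaction. The resulting product state obeys a law of large numbers, and
$\cH_N$ has room for about $T/L$ blocks.

The third observation is that, when $\hat M^P$ is a scalar for some
$P=2T+\cO(1)$, the orbit of $W(k)$ consists essentially of one stretch of $u$'s
and one stretch of $v$'s. The product state is then an approximate eigenvector
of the average of $W(k)$ over the period, with eigenvalue
$\frac12(\mu_1+\mu_2)(e_k)$. These averages commute with $\hat M$, and this
allows us to select a true eigenstate.

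A \emph{sequence of minimal periods of type $c$} is a sequence $N\to\infty$,
together with integers $P=P(N)\ge1$, such that $\hat M^P$ is a scalar on $\cH_N$
and
\begin{equation}\label{e:type}
\frac{\Lambda^n-\Lambda^{n-P}}{N}=c,\qquad n=\lfloor P/2\rfloor .
\end{equation}
Such sequences exist for every $M$. Every sequence with quantum period
$2T+\cO(1)$, in particular that of \cite{FND}, splits into finitely many of them
(Lemma~\ref{l:period}). For Arnold's map
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ one may take the
halves of the Fibonacci numbers $F_{6j}$, that is $N=4,72,1292,\dots$; then
$c=2\sqrt5$ and $z_l=\sqrt5\,l\bmod\Z^2$.

We can now state the classification.

\begin{theo}\label{t:class}
Fix a sequence of minimal periods of type $c$. For $\mu\in\fM$ the following are
equivalent.
\begin{enumerate}
\item[(i)] $\mu$ is the semiclassical measure of eigenstates of $\hat M$ along
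a subsequence.
\item[(ii)] $\mu(f+g)\le\max\spec H_c(f,g)$ for all real trigonometric
polynomials $f,g$.
\item[(iii)] $\mu=\frac12(\mu_1+\mu_2)$, where $\mu_1,\mu_2\in\fM$ are
$c$-conjugate.
\item[(iv)] For every $N\ge2$ in the sequence there is a normalized eigenstate
$\psi_N$ of $\hat M$ such that, for all $f\in C^\infty(\T)$,
$$
\big|\langle\psi_N|\hat f|\psi_N\rangle-\mu(f)\big|
\le C\,\|f\|_{H^2}\,(\log N)^{-1/3},
$$
where $C$ depends only on $M$ and $c$.
\end{enumerate}
\end{theo}

We denote this set of measures by $\fS_c$. Every $\nu$ is conjugate to $dx$, so
(iii) contains the examples of \cite{FND,FN}. It contains many others.

\begin{theo}\label{t:sing}
Let $c$ be the type of a sequence of minimal periods.
\begin{enumerate}
\item[(i)] $\fS_c$ contains an explicit singular continuous measure for which
$M$ is Bernoulli, namely the convolution of the measures \eqref{e:eta} and
\eqref{e:gamma}.
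\item[(ii)] $\fS_c$ is compact, convex, and stable under convolution with
elements of $\fM$. Its ergodic singular continuous elements form a dense
$G_\delta$ subset.
\item[(iii)] For every $\epsilon>0$, some ergodic element of $\fS_c$ has
Kolmogorov--Sinai entropy less than $\lambda/2+\epsilon$.
\end{enumerate}
\end{theo}

Our last result assumes nothing about the quantum period. For $\tau\in\R/\Z$, let
$\fM(\tau)$ be the set of semiclassical measures obtained along sequences
$N\to\infty$ such that $T\to\tau$ modulo $1$. By compactness, every
semiclassical measure lies in some $\fM(\tau)$.

\begin{theo}\label{t:generic}
For Lebesgue almost every $\tau$,
$$
\fM(\tau)=\Big\{\tfrac12(\nu+dx):\ \nu\in\fM\Big\}.
$$
The inclusion $\supset$ holds for every $\tau$. For a dense set of $\tau$,
$\fM(\tau)$ also contains singular continuous measures.
\end{theo}

These results may be compared with the known constraints on a semiclassical
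measure of $M$. Its pure point part weighs no more than its Lebesgue part
\cite{FN}, its entropy is at least $\lambda/2$ \cite{Br,Ri}, and it has full
support \cite{Sc}. Theorem~\ref{t:sing} shows that the entropy bound remains
optimal among ergodic measures. All eigenstates equidistribute along a set of
$N$ of density one \cite{KR}, and a particular family of short-period eigenstates
was recently shown to equidistribute \cite{Ko}. Singular limits were already
known in other models: on invariant subtori for reducible automorphisms in
higher dimension \cite{Ke}, and for the Walsh-quantized baker's map and related
interval maps \cite{AN,Gu}.

Several of our tools have precedents. The short periods come from \cite{BoDB},
and the comparison of observables one Ehrenfest time apart is central in
\cite{FND,FN}. Our product states are modelled on the tensor product eigenstates
of \cite{AN,Gu}. There the Hilbert space factorizes exactly, whereas here an
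approximate factorization has to be built. Relations like \eqref{e:pair} define
noncommutative tori, on which the contrast between special and typical
deformation parameters is known \cite{BNS,NT}. Random sums of homoclinic points
appear in \cite{SV}, and Baire arguments for ergodicity in \cite{Sig}.

\section{Cat maps and their quantization}\label{s:torus}

\subsection{The classical map and the points $z_l$}

For $x\in\R^2$ we write $|x|=\max(|x_1|,|x_2|)$ and $x=x_++x_-$, where
$Mx_\pm=\Lambda^{\pm1}x_\pm$. The induced distance on $\T$ is denoted by
$\dist$, and $x\wedge y=x_1y_2-x_2y_1$. We set
$$
Q_K=\{l\in\Z^2:|l|\le K\},\qquad \ell_k=\log(2+|k|),\qquad
F_{k,s}=\frac1s\sum_{t=0}^{s-1}e_k\circ M^t .
$$
The letter $C$ denotes positive constants that depend only on $M$ and $c$. We
will often use
$$
|M^tx|\le C\e^{\lambda|t|}|x|,\qquad e_{Mk}(Mx)=e_k(x),\qquad
|e_k(x)-e_k(y)|\le C|k|\dist(x,y).
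$$
The map $l\mapsto z_l$ is a homomorphism, and $z_{Ml}=Mz_l$. The following
diophantine lemma, proved in the Appendix, says that its values are evenly
spread.

\begin{lem}\label{l:dioph}
Let $c\neq0$.
\begin{enumerate}
\item[(a)] For $l\in\Z^2\setminus\{0\}$, each of $|l_+|$, $|l_-|$ and
$\dist(z_l,0)$ is at least $1/(C|l|)$.
\item[(b)] For $K>0$, every point of $\T$ is within $C/K$ of some $z_l$ with
$l\in Q_K$.
\end{enumerate}
\end{lem}

\subsection{The quantum map}

We use the standard quantization \cite{HB,BDB}, with the conventions of
\cite[Section 3.2]{FND}. Thus $\cH_N$ stands for $\cH_{N,\theta}$, where the
Bloch angle $\theta$ is any angle preserved by $\hat M$ and may depend on $N$.
The unitary operators $W(k)=\hat T_{k/N}$ act irreducibly on $\cH_N$ and satisfy
\begin{equation}\label{e:weyl}
W(k)W(l)=\e^{-\mi\pi k\wedge l/N}\,W(k+l),\qquad
\hat MW(k)\hat M^{-1}=W(Mk),
\end{equation}
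together with $\tr W(k)=0$ for $k\notin N\Z^2$. In particular
\begin{equation}\label{e:comm}
W(k)W(l)=e_k(l/N)\,W(l)W(k).
\end{equation}
One may always take $\theta=(0,0)$ for even $N$ and $\theta=(\pi,\pi)$ for odd
$N$. With this choice $W(Nk)=\pm I$.

The quantization of $f=\sum f_ke_k$ is $\hat f=\sum f_kW(k)$. A sequence of
normalized eigenstates $\psi_N$ has \emph{semiclassical measure} $\mu$ if
$\langle\psi_N|W(k)|\psi_N\rangle\to\mu(e_k)$ for all $k$. Such a measure belongs
to $\fM$.

\subsection{Minimal periods}

\begin{lem}\label{l:period}
(a) Along a sequence of minimal periods of type $c$, we have
$C^{-1}N\le\e^{\lambda n}\le CN$ and
\begin{equation}\label{e:approx}
\Big|\frac{M^nl}{N}-c\,l_+\Big|\le\frac{C|l|}{N^2}.
\end{equation}
Moreover the points $z_l$ are homoclinic:
\begin{equation}\label{e:homoclinic}
\dist(z_{M^tl},0)\le C|l|\,\e^{-\lambda|t|}\qquad(t\in\Z).
\end{equation}

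(b) A sequence $N\to\infty$ along which $\hat M^P$ is a scalar for some
$1\le P\le2T+\cO(1)$ is, up to finitely many terms, a finite union of sequences
of minimal periods.

(c) For every even $d>0$ there is a sequence of minimal periods with
$|c|=d\,|\Lambda-\Lambda^{-1}|$.
\end{lem}

\begin{proof}
If $\hat M^P$ is a scalar, then $W(M^Pk)=W(k)$ for all $k$. The trace property
gives $M^P\equiv I\bmod N$. Hence $Y=(M^n-M^{n-P})/N$ is an integer matrix. Its
eigenvalue on the unstable line is the left side of \eqref{e:type}, and its
eigenvalue on the stable line is the Galois conjugate of that number.

(a) The bounds on $\e^{\lambda n}$ follow from
$|c|N=\e^{\lambda n}|1-\Lambda^{-P}|$. They give \eqref{e:approx}, because
$M^nl/N-c\,l_+=(\Lambda^{n-P}l_++\Lambda^{-n}l_-)/N$. Let $c'$ be the conjugate
of $c$. Since $YM^tl\in\Z^2$, we have
$$
z_{M^tl}=c\Lambda^tl_+=-c'\Lambda^{-t}l_-\quad\bmod\Z^2,
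$$
and \eqref{e:homoclinic} follows.

(b) The integer matrices $Y$ are bounded, so they take finitely many values.

(c) The integers $p_n=(\Lambda^n-\Lambda^{-n})/(\Lambda-\Lambda^{-1})$ satisfy
$p_0=0$ and $p_{n+1}=(\tr M)p_n-p_{n-1}$. They are periodic modulo $d$, so $d$
divides $p_n$ for infinitely many $n>0$. For those $n$ take $N=|p_n|/d$, with the
Bloch angle given above. From $M^n-M^{-n}=p_n(M-M^{-1})$ we get
$M^{2n}\equiv I\bmod2N$. By \eqref{e:weyl}, $W(k+2Nl)=W(k)$. Thus $\hat M^{2n}$
commutes with every $W(k)$ and is a scalar. With $P=2n$, the left side of
\eqref{e:type} is $\pm d(\Lambda-\Lambda^{-1})$, and one of the two signs occurs
infinitely often.
\end{proof}

\section{Conjugate measures}\label{s:conj}

In this section $c\ne0$ is arbitrary.

\subsection{Elementary properties}

Let $(u,v)$ be a $c$-pair. The spectral theorem defines operators $F(u)$ and
$F(v)$ for bounded Borel functions $F$ on $\T$, with $e_k(u)=u_k$ and
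$e_k(v)=v_k$. Relation \eqref{e:pair} becomes
\begin{equation}\label{e:shift}
F(u)\,v_l=v_l\;\big[F(\cdot+z_l)\big](u).
\end{equation}
Under \eqref{e:conj} we have $\|F(u)\xi\|=\|F\|_{L^2(\mu_1)}$ and
$\|F(v)\xi\|=\|F\|_{L^2(\mu_2)}$. For the pair \eqref{e:standard},
$H_c(f,g)=f(U)+g(V)$, and a unit vector $b$ defines the conjugate measures
\begin{equation}\label{e:marginals}
\mu_1=\sum_l|b_l|^2\,\delta_{z_l},\qquad
\mu_2=\Big|\sum_lb_le_l\Big|^2dx .
\end{equation}

We pass to limits by means of ultraproducts. Given Hilbert spaces $\cK_j$ and a
free ultrafilter, equip the bounded sequences $(\xi_j)$ with the limit of the
scalar products, divide by the null sequences, and complete. A sequence of
unitary operators defines a unitary operator on this space. An identity that
holds up to an error tending to zero in norm holds exactly there.

\begin{prop}\label{p:elem}
The set of $c$-conjugate pairs is convex, weak-$*$ closed, and invariant under
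$(\mu_1,\mu_2)\mapsto(M^t_*\mu_1,M^t_*\mu_2)$ for $t\in\Z$. If $(\mu_1,\mu_2)$
belongs to it, so does $(\mu_1*\nu_1,\mu_2*\nu_2)$ for any probability measures
$\nu_1,\nu_2$. It contains $(\nu,dx)$ for every $\nu$.
\end{prop}

\begin{proof}
Convexity follows by taking direct sums, and closedness by taking ultraproducts.
Invariance holds because $k\mapsto u_{M^{-t}k}$ and $l\mapsto v_{M^{-t}l}$ again
form a $c$-pair. For convolutions, use $u_k\otimes e_k\otimes1$ and
$v_l\otimes1\otimes e_l$ on $\cK\otimes L^2(\nu_1)\otimes L^2(\nu_2)$, with the
vector $\xi\otimes1\otimes1$. Finally, $b=\delta_0$ in \eqref{e:marginals} gives
the pair $(\delta_0,dx)$, which we convolve with $(\nu,\delta_0)$.
\end{proof}

\subsection{The constraint on eigenstates}

\begin{prop}\label{p:nec}
Let $\psi_N$ be eigenstates with semiclassical measure $\mu$, and suppose that
$\Lambda^n/N\to c$ for some integers $n=n(N)$. Then $\mu$ is $c$-conjugate to
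itself.
\end{prop}

\begin{proof}
In the ultraproduct of the spaces $\cH_N$, let $u_k$, $v_l$ and $\xi$ be defined
by $W(k)$, $W(M^nl)$ and $\psi_N$. Since $M$ preserves $\wedge$, \eqref{e:weyl}
shows that $u$ and $v$ are representations of $\Z^2$. Since $M^nl/N\to c\,l_+$,
\eqref{e:comm} gives \eqref{e:pair}. Finally, $W(k)$ and
$W(M^nk)=\hat M^nW(k)\hat M^{-n}$ have the same expectation in an eigenstate.
\end{proof}

\subsection{Reduction to a finite box}

We now show that any $c$-pair is imitated by the pair \eqref{e:standard} in a box
of size $K$, for all frequencies small compared with $K$. It is essential below
that the size of the box and the range of frequencies are of the same order.
Operators are extended to tensor products by the identity, without change of
notation.

\begin{prop}\label{p:box}
Let $(u,v)$ be a $c$-pair on $\cK$ and let $K\ge1$. There is an isometry
$S:\cK\to\ell^2(\Z^2)\otimes\cK$, with range in $\ell^2(Q_K)\otimes\cK$, such that
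$$
\|U_kS-Su_k\|+\|V_kS-Sv_k\|\le C|k|/K\qquad(k\in\Z^2).
$$
\end{prop}

\begin{proof}
We may assume $|k|\le K$. By Lemma~\ref{l:dioph}(b) there is $\delta=C/K$ such
that every $x\in\T$ is within $\delta$ of some $z_l$ with $l\in Q_{K/2}$. By
Lemma~\ref{l:dioph}(a), the points $z_l$, $l\in Q_{2K}$, are $1/(CK)$-separated,
so at most $C$ of them are within $\delta$ of $x$. Put
$$
w(l)=\max(0,1-|l|/K),\qquad a_l(x)=w(l)\,\mathbf 1_{\{\dist(x,z_l)\le\delta\}}.
$$
The vector $a(x)\in\ell^2(\Z^2)$ has norm at least $1/2$. Define
$$
\chi_l(x)=\frac{a_l(x)}{\|a(x)\|},\qquad (S\xi)_l=v_{-l}\,\chi_l(u)\,\xi .
$$
Since $\sum_l\chi_l^2=1$, the map $S$ is an isometry with the required range.

The $l$-th component of $(U_kS-Su_k)\xi$ is
$v_{-l}\,[\chi_l\cdot(e_k(z_l)-e_k)](u)\,\xi$. Hence
$$
\|U_kS-Su_k\|^2\le\sup_x\sum_l\chi_l(x)^2\,|e_k(z_l)-e_k(x)|^2\le(C|k|\delta)^2 .
$$
By \eqref{e:shift}, the component of index $l+k$ of $(V_kS-Sv_k)\xi$ is
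$v_{-l}\,[\chi_l-\chi_{l+k}(\cdot+z_k)](u)\,\xi$. Hence
$$
\|V_kS-Sv_k\|^2\le\sup_x\sum_l|\chi_l(x)-\chi_{l+k}(x+z_k)|^2 .
$$
Now $a_{l+k}(x+z_k)=w(l+k)\,\mathbf 1_{\{\dist(x,z_l)\le\delta\}}$. This differs
from $a_l(x)$ for at most $C$ values of $l$, and by at most $|k|/K$. The two
vectors are therefore within $C|k|/K$ of each other. Both have norm at least
$1/2$, so the same bound holds after they are normalized.
\end{proof}

A first consequence is a test for conjugacy.

\begin{prop}\label{p:harper}
Two probability measures $\mu_1,\mu_2$ are $c$-conjugate if and only if
$\mu_1(f)+\mu_2(g)\le\max\spec H_c(f,g)$ for all real trigonometric polynomials
$f,g$.
\end{prop}

\begin{proof}
If they are conjugate, Proposition~\ref{p:box} gives
$$
\mu_1(f)+\mu_2(g)=\langle S\xi|H_c(f,g)|S\xi\rangle+\cO_{f,g}(1/K),
$$
and we let $K\to\infty$. If they are not, the Hahn--Banach theorem strictly
separates $(\mu_1,\mu_2)$ from the compact convex set of conjugate pairs by two
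real continuous functions $f,g$. By uniform approximation, these may be taken to
be trigonometric polynomials. The set contains the pairs \eqref{e:marginals}, so
$\mu_1(f)+\mu_2(g)>\sup_{\|b\|=1}\langle b|H_c(f,g)|b\rangle$.
\end{proof}

\section{Product states and their evolution}\label{s:product}

In Sections~\ref{s:product}--\ref{s:sing} we fix a sequence of minimal periods of
type $c$.

\subsection{Independent blocks}

The next proposition is the law of large numbers announced in the introduction.

\begin{prop}\label{p:blocks}
Let $\mu_1,\mu_2\in\fM$ be $c$-conjugate. Let $L\ge C$ be an odd integer, let
$J\ge0$, and let $\cI$ be the interval of $(2J+1)L$ integers centred at $0$. There
are a Hilbert space $\cK'$ and a unit vector $\Phi\in\ell^2(\Z^2)\otimes\cK'$,
supported in $|l|\le C\e^{\lambda|\cI|/2}$, such that for every interval
$I\subset\cI$ and every $k$,
\begin{equation}\label{e:lln}
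\Big\|\sum_{t\in I}\big(U_{M^tk}-\mu_1(e_k)\big)\Phi\Big\|
\le C\ell_k\Big(\sqrt{L|I|}+\frac{|I|}{L}+L\Big).
\end{equation}
The same bound holds with $V,\mu_2$ in place of $U,\mu_1$.
\end{prop}

\begin{proof}
Put $K=\kappa\,\e^{\lambda L/2}$, where the small constant $\kappa$ is fixed in
the next paragraph. The condition $L\ge C$ ensures that $K\ge1$. The index $j$
runs over $\{-J,\dots,J\}$.

We claim that the sums $\sum_jM^{jL}l_j$, with $l_j\in Q_{2K}$, are all distinct.
Otherwise $\sum_jM^{jL}l_j=0$ for some $l_j\in Q_{4K}$ that are not all zero. Let
$j$ be the largest index with $l_j\ne0$. Projecting on the unstable line and
using Lemma~\ref{l:dioph}(a), we find
$$
\frac1{CK}\le|(l_j)_+|\le\sum_{i<j}\e^{-\lambda(j-i)L}|(l_i)_+|
\le CK\e^{-\lambda L}=\frac{C\kappa^2}{K}.
$$
This is impossible for small $\kappa$. We therefore obtain an isometry
$$
\Gamma:\bigotimes_j\ell^2(Q_{2K})\to\ell^2(\Z^2),\qquad
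\bigotimes_j\delta_{l_j}\mapsto\delta_{\sum_jM^{jL}l_j},
$$
whose range is supported in
$|l|\le CK\e^{\lambda JL}\le C\e^{\lambda|\cI|/2}$.

A superscript $(j)$ will mean that an operator acts on the $j$-th factor. Let
$|k|\le K$. On $\bigotimes_j\ell^2(Q_K)$ we have exactly
$V_{M^{jL}k}\Gamma=\Gamma V_k^{(j)}$. As for $U_{M^{jL}k}$, it multiplies the
image of $\bigotimes_i\delta_{l_i}$ by
$$
e_k(z_{l_j})\prod_{i\ne j}e_k\big(z_{M^{(i-j)L}l_i}\big).
$$
By \eqref{e:homoclinic}, the product over $i\neq j$ differs from $1$ by at most
$C|k|K\e^{-\lambda L}\le C|k|/K$. Both operators being diagonal, we get
$\|U_{M^{jL}k}\Gamma-\Gamma U_k^{(j)}\|\le C|k|/K$.

Let $(u,v)$ on $\cK$ and $\xi$ be as in \eqref{e:conj}, and let $S$ be given by
Proposition~\ref{p:box}. Put $\cK'=\bigotimes_j\cK$. Then
$\Theta=\Gamma\circ\bigotimes_jS$ is an isometry from $\cK'$ to
$\ell^2(\Z^2)\otimes\cK'$, and
\begin{equation}\label{e:theta}
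\|U_{M^{jL}k}\Theta-\Theta u_k^{(j)}\|+\|V_{M^{jL}k}\Theta-\Theta v_k^{(j)}\|
\le C\min(1,|k|/K).
\end{equation}
This holds for all $k$, since it is trivial for $|k|>K$. We set
$\Xi=\bigotimes_j\xi$ and $\Phi=\Theta\Xi$.

The $j$-th block of times consists of the $t=jL+r$ with $|r|<L/2$. Apply
\eqref{e:theta} to the vectors $M^rk$. The sum of the errors over the block is
at most
$$
C\sum_{|r|<L/2}\min\big(1,|k|\e^{\lambda(|r|-L/2)}\big)\le C\ell_k .
$$
Up to this error, the block contributes $\Theta X_j$ to the sum in \eqref{e:lln},
where
$$
X_j=\sum_{|r|<L/2}\big(u^{(j)}_{M^rk}-\mu_1(e_k)\big)\Xi .
$$
Because $\mu_1$ is invariant, the $j$-th factor of $X_j$ is orthogonal to $\xi$.
Its other factors are equal to $\xi$. The $X_j$ are therefore mutually
orthogonal, and $\|X_j\|\le2L$. The interval $I$ consists of $b\le|I|/L$ complete
blocks and at most $2L$ other times. The left side of \eqref{e:lln} is thus at
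most $2L\sqrt b+Cb\,\ell_k+4L$. The proof for $V$ is the same.
\end{proof}

\subsection{From the lattice to the torus}

To transfer $\Phi$ to the torus, we will replace $\delta_l$ by the translate by
$M^nl/N$ of a state localized at the origin. In \cite{FND} the localized state is
a coherent state. We use a mixed state instead, whose translates are exactly
orthogonal.

\begin{prop}\label{p:embed}
There is $\kappa'>0$ such that, for $N\ge C$ in the sequence and
$R=\kappa'\sqrt N$, there is an isometry $E:\ell^2(Q_{2R})\to\cH_N\otimes\C^N$
with
$$
\|W(k)Eb-EU_kb\|+\|W(M^nk)Eb-EV_kb\|\le C|k|N^{-1/2}\|b\|
$$
for all $k\in Q_R$ and $b\in\ell^2(Q_R)$.
\end{prop}

\begin{proof}
We realize $\cH_N\otimes\C^N$ as the space of operators on $\cH_N$, with scalar
product $N^{-1}\tr(A^*B)$. The operators of $\cH_N$ act on it by left
multiplication. The $W(k)$ with $k$ distinct modulo $N$ are orthonormal.

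The vectors $M^nl+m$, with $l,m\in Q_{2R}$, are distinct modulo $N$. Indeed,
suppose that $M^nl+m\equiv0$ with $l,m\in Q_{4R}$. If $l\ne0$, then
Lemma~\ref{l:dioph}(a) and \eqref{e:approx} give
$$
\frac1{CR}\le\dist(z_l,0)\le\frac{4R}{N}+\frac{CR}{N^2},
$$
which fails for small $\kappa'$. So $l=0$, and then $m=0$ because $4R<N$. It
follows that, whenever $A$ is in the span of the $W(m)$ with $m\in Q_{2R}$,
\begin{equation}\label{e:orth}
\Big\|\sum_{l\in Q_{2R}}b_l\,W(M^nl)A\Big\|=\|b\|\,\|A\| .
\end{equation}

Let $w(m)=\max(0,1-|m|/R)$, so that $\|w\|_{\ell^2}\ge R/C$, and put
$$
\Omega=\frac1{\|w\|}\sum_mw(m)W(m),\qquad Eb=\sum_lb_l\,W(M^nl)\,\Omega .
$$
By \eqref{e:orth}, $E$ is an isometry. For $k\in Q_R$, the operator
$\|w\|(W(k)\Omega-\Omega)$ is a combination of the $W(m)$, $m\in Q_{2R}$. By
\eqref{e:weyl}, its coefficients are bounded by $|k|/R+C|k|R/N$. Hence
\begin{equation}\label{e:vacuum}
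\|W(k)\Omega-\Omega\|\le C|k|N^{-1/2}.
\end{equation}
For $b\in\ell^2(Q_R)$, \eqref{e:weyl} and \eqref{e:comm} give
\begin{align*}
W(M^nk)Eb&=\sum_lb_l\,\e^{-\mi\pi k\wedge l/N}\,W(M^n(l+k))\,\Omega,\\
W(k)Eb&=\sum_lb_l\,e_k(M^nl/N)\,W(M^nl)\,W(k)\Omega .
\end{align*}
In the first line, the phases are within $C|k|R/N$ of $1$. In the second, they
are within $C|k|R/N^2$ of $e_k(z_l)$, by \eqref{e:approx}. The proposition follows
from \eqref{e:orth} and \eqref{e:vacuum}.
\end{proof}

\section{Eigenstates with a prescribed limit}\label{s:eigen}

We now use the periodicity of $\hat M$ to turn the product states into
eigenstates.

\begin{proof}[Proof of Theorem \ref{t:class}]
By Proposition~\ref{p:harper}, (ii) says that $\mu$ is conjugate to itself. So
(i) implies (ii) by Proposition~\ref{p:nec}, and (ii) implies (iii) with
$\mu_1=\mu_2=\mu$. Clearly (iv) implies (i).

It remains to deduce (iv) from (iii). We may assume that $N$ is large, since
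$\sum|f_k|\le C\|f\|_{H^2}$ makes the bound trivial for bounded $N$. Let $L$ be an
odd integer with $|L-n^{1/3}|\le1$. Let $J$ be the largest integer such that
$|\cI|=(2J+1)L\le n-C_1$. Since $R\ge\e^{\lambda n/2}/C$, we can fix the constant
$C_1\ge0$ so that the vector $\Phi$ of Proposition~\ref{p:blocks} is supported in
$Q_R$. Define the unit vector
$$
\Psi=E\Phi\in\cH_N\otimes\C^N\otimes\cK' .
$$
Because $\hat M^P$ is a scalar, $W(M^tk)$ is $P$-periodic in $t$, and the average
$$
\overline W(k)=\frac1P\sum_{t\bmod P}W(M^tk)
$$
commutes with $\hat M$.

Fix $k$, and let $I_k$ be the interval, possibly empty, of the $t\in\cI$ with
$|t|\le n/2-C_2\ell_k$. For a large enough constant $C_2$, we have $M^tk\in Q_R$
for all $t\in I_k$, and a geometric summation gives
\begin{equation}\label{e:geom}
\sum_{t\in I_k}|M^tk|\,N^{-1/2}\le C .
\end{equation}
Since $|I_k|\le n$ and $P\in\{2n,2n+1\}$, the intervals $I_k$ and $n+I_k$ are
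disjoint modulo $P$. Together they miss at most $C(L+\ell_k)$ residues. As
$2\mu=\mu_1+\mu_2$, the vector $P\,(\overline W(k)-\mu(e_k))\Psi$ is within
$C(L+\ell_k)$ of
$$
\sum_{t\in I_k}\big(W(M^tk)-\mu_1(e_k)\big)\Psi
+\sum_{t\in I_k}\big(W(M^nM^tk)-\mu_2(e_k)\big)\Psi .
$$
By Proposition~\ref{p:embed} and \eqref{e:geom}, this is in turn within $C$ of
$$
E\sum_{t\in I_k}\big(U_{M^tk}-\mu_1(e_k)\big)\Phi
+E\sum_{t\in I_k}\big(V_{M^tk}-\mu_2(e_k)\big)\Phi .
$$
Proposition~\ref{p:blocks} now yields
\begin{equation}\label{e:main}
\big\|(\overline W(k)-\mu(e_k))\Psi\big\|
\le C\ell_k\Big(\sqrt{\frac Ln}+\frac1L+\frac Ln\Big)\le C\ell_k\,n^{-1/3}.
\end{equation}

Consider the nonnegative operator on $\cH_N$
$$
D=\sum_{k\in\Z^2}(1+|k|)^{-4}\,
\big(\overline W(k)-\mu(e_k)\big)^*\big(\overline W(k)-\mu(e_k)\big).
$$
By \eqref{e:main}, $\langle\Psi|D|\Psi\rangle\le Cn^{-2/3}$, so the lowest
eigenvalue of $D$ is at most $Cn^{-2/3}$. Since $D$ commutes with $\hat M$, the
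corresponding eigenspace contains a normalized eigenstate $\psi_N$ of $\hat M$.
In this state $W(k)$ and $\overline W(k)$ have the same expectation. Therefore
$$
\sum_k(1+|k|)^{-4}\,\big|\langle\psi_N|W(k)|\psi_N\rangle-\mu(e_k)\big|^2
\le\langle\psi_N|D|\psi_N\rangle\le Cn^{-2/3}.
$$
The Cauchy--Schwarz inequality gives (iv), because $n=T+\cO(1)$.
\end{proof}

\section{Singular semiclassical measures}\label{s:sing}

We have just seen that $\fS_c$ is the set of invariant measures that are conjugate
to themselves. By Proposition~\ref{p:elem}, it is compact, convex and stable under
convolution with $\fM$. This section proves the rest of Theorem~\ref{t:sing}.

\subsection{A Bernoulli example}

We use two classical facts. First, let $\varphi$ be a H\"older function on $\T$.
As $s\to\infty$, the normalized measures
$Z_s^{-1}\exp(\sum_{|t|\le s}\varphi\circ M^t)\,dx$ converge weakly to the
equilibrium state of $\varphi$ (see \cite{Si} and \cite[Chapter 7]{Ru}; here $dx$
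is the measure of maximal entropy). This state is non-atomic and Bernoulli
\cite{Bow}. Second, products and nontrivial factors of Bernoulli systems are
Bernoulli \cite{Or}.

Fix $m\in\Z^2\setminus\{0\}$ and $0<\alpha<1/2$. Let $(\epsilon_t)_{t\in\Z}$ be
independent random variables, equal to $1$ with probability $\alpha$ and to $0$
otherwise. Define
\begin{align}
\eta&=\text{the law of }\ \sum_{t\in\Z}\epsilon_t\,z_{M^tm},\label{e:eta}\\
\gamma&=\lim_{s\to\infty}\ \prod_{|t|\le s}
\Big(1+2\sqrt{\alpha(1-\alpha)}\,\cos(2\pi\,x\wedge M^tm)\Big)\,dx .\label{e:gamma}
\end{align}
The series converges uniformly by \eqref{e:homoclinic}, so $\eta$ is an invariant
measure and a factor of a Bernoulli shift. The proof below shows that the limit
$\gamma$ exists.

\begin{prop}\label{p:example}
The measures $\eta$ and $\gamma$ are $c$-conjugate. The measure $\eta*\gamma$
belongs to $\fS_c$, and it is Bernoulli and singular continuous.
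\end{prop}

\begin{proof}
Consider the trigonometric polynomial
$$
B_s=\prod_{|t|\le s}\big(\sqrt{1-\alpha}+\sqrt\alpha\,e_{M^tm}\big)=\sum_lb_le_l .
$$
Since $|\Lambda|>2$, the frequencies $l=\sum\epsilon_tM^tm$ with
$\epsilon_t\in\{0,1\}$ have distinct unstable components. So $|b_l|^2$ is the
probability of the corresponding $(\epsilon_t)_{|t|\le s}$, and $\|b\|=1$. In
\eqref{e:marginals}, the first measure is then the law of the partial sum of
\eqref{e:eta}. The second is the partial product of \eqref{e:gamma}, which
therefore has mass one. It converges to the equilibrium state of the smooth
function $\log\big(1+2\sqrt{\alpha(1-\alpha)}\cos(2\pi x\wedge m)\big)$.

By Proposition~\ref{p:elem}, the limit $(\eta,\gamma)$ is a conjugate pair, and so
is $(\eta*\gamma,\gamma*\eta)$. Hence $\eta*\gamma\in\fS_c$. This measure has no
atoms, because $\gamma$ has none. It is a factor of $\eta\times\gamma$ under
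addition, so it is Bernoulli.

All the terms in the Fourier expansion of the product \eqref{e:gamma} have
nonnegative coefficients, whence $\gamma(e_m)\ge\sqrt{\alpha(1-\alpha)}$. Also
$$
\eta(e_m)=\prod_{t\in\Z}\big(1-\alpha+\alpha\,e_m(z_{M^tm})\big)\ne0,
$$
because the product converges absolutely and, as $\alpha<1/2$, no factor
vanishes. Thus $(\eta*\gamma)(e_m)\neq0$ and $\eta*\gamma\ne dx$. Distinct ergodic
measures are mutually singular.
\end{proof}

\subsection{Density of the ergodic measures}

\begin{prop}\label{p:dense}
The ergodic measures form a dense $G_\delta$ subset of $\fS_c$.
\end{prop}

\begin{proof}
For $k\in\Z^2$ and rational $\epsilon>0$, let $O_{k,\epsilon}$ be the set of
$\nu\in\fS_c$ for which the variance of $F_{k,s}$ is less than $\epsilon$ for some
$s$. This set is open in $\fS_c$. The variance of $F_{k,s}$ is at least that of the
conditional expectation of $e_k$ on the invariant sets, and converges to it as
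$s\to\infty$. So the intersection of the $O_{k,\epsilon}$ is the set of ergodic
elements. By Baire's theorem, it suffices to show that each $O_{k,\epsilon}$ is
dense.

Let $\mu\in\fS_c$. Apply Proposition~\ref{p:blocks} to the pair $(\mu,\mu)$, with
$L$ fixed, and define probability measures by
$$
\nu_1^J(e_k)=\frac1{|\cI|}\sum_{t\in\cI}\langle\Phi|U_{M^tk}|\Phi\rangle,\qquad
\nu_2^J(e_k)=\frac1{|\cI|}\sum_{t\in\cI}\langle\Phi|V_{M^tk}|\Phi\rangle .
$$
They are conjugate by Proposition~\ref{p:elem}. For $s=L^3$,
$$
\int|F_{k,s}-\mu(e_k)|^2\,d\nu_1^J=\frac1{|\cI|}\sum_{t\in\cI}
\Big\|\frac1s\sum_{t-s<r\le t}\big(U_{M^rk}-\mu(e_k)\big)\Phi\Big\|^2 .
$$
Except for at most $s$ values of $t$, the inner sum runs over a subinterval of
$\cI$, and \eqref{e:lln} bounds the norm by $C\ell_k/L$. The same holds for
$\nu_2^J$.

Let $(\nu_1,\nu_2)$ be a limit point as $J\to\infty$. These two measures are
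invariant and conjugate. By Theorem~\ref{t:class}, $\mu_L=\frac12(\nu_1+\nu_2)$
belongs to $\fS_c$, and for every $k$,
$$
\|F_{k,L^3}-\mu(e_k)\|_{L^2(\mu_L)}\le C\ell_k/L .
$$
Since $\mu_L(F_{k,s})=\mu_L(e_k)$, this shows that $\mu_L\to\mu$ as $L\to\infty$.
It also shows that $\mu_L\in O_{k,\epsilon}$ for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sing}]
Part (i) is Proposition~\ref{p:example}.

For (ii), note that $\fS_c$ is convex and has more than one point, so $dx$ is not
isolated in it. By Proposition~\ref{p:dense}, the ergodic elements other than $dx$
form a dense $G_\delta$, and they are singular. If one of them had an atom, it
would be carried by a periodic orbit, hence by points with a common denominator
$q$. In \eqref{e:conj} we would have $u_{qk}\xi=v_{ql}\xi=\xi$ for all $k,l$.
Then \eqref{e:pair} would give $e_k(z_{q^2l})=1$ for all $k,l$, contradicting
Lemma~\ref{l:dioph}(a).

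For (iii), recall that the entropy is affine and upper semicontinuous on $\fM$
\cite[Chapter 8]{Wa}. The measure $\frac12(\delta_0+dx)\in\fS_c$ has entropy
$\lambda/2$. So the ergodic elements of $\fS_c$ close enough to it have entropy
less than $\lambda/2+\epsilon$.
\end{proof}

\section{Generic values of the Ehrenfest time}\label{s:generic}

The product states relied on the points $z_l$ being homoclinic. For typical $c$
their forward orbits behave instead like random sequences, and this forces a
large Lebesgue component.

Call $c\neq0$ \emph{generic} if, for all $k,l\in\Z^2\setminus\{0\}$ and $r\ge1$,
\begin{equation}\label{e:generic}
\lim_{s\to\infty}\frac1s\sum_{t=0}^{s-1}
\exp\big(2\pi\mi\,c\,\Lambda^t(\Lambda^r-1)\,l_+\wedge k\big)=0 .
\end{equation}
The unstable line is irrational, so $l_+\wedge k\ne0$. By Weyl's metric theorem,
if real numbers $x_t$ satisfy $\inf_{t\ne t'}|x_t-x_{t'}|>0$, then $(cx_t)$ is
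equidistributed modulo one for almost every $c$ \cite[Chapter 1, \S4]{KN}. Hence
almost every $c$ is generic.

\begin{prop}\label{p:generic}
If $c$ is generic and $\mu\in\fM$ is $c$-conjugate to itself, then
$\mu\ge\frac12dx$.
\end{prop}

\begin{proof}
Let $X$ be the set of points $x$ such that $F_{k,s}(x)$ does not tend to $0$ for
some $k\ne0$. It is an invariant Borel set of Lebesgue measure zero. For $k\ne0$,
$$
\int_{\T\setminus X}e_k\,d\mu=\int_{\T\setminus X}F_{k,s}\,d\mu\longrightarrow0,
$$
so the restriction of $\mu$ to $\T\setminus X$ is $(1-\mu(X))\,dx$. We must show
that $\mu(X)\le1/2$. By Birkhoff's theorem, $F_{k,s}$ converges to a function
$F_k$, $\mu$-almost everywhere and in $L^2(\mu)$. Up to a $\mu$-null set, $X$ is
the union of the sets $\{F_k\ne0\}$ with $k\ne0$.

Fix $k,l\ne0$ and put $y_t=e_k(M^tz_l)\;e_k\circ M^t\in L^2(\mu)$. Since $\mu$ is
invariant, $\langle y_t|y_{t+r}\rangle$ is the $t$-th term of \eqref{e:generic}
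times a constant independent of $t$. Its averages over $t$ therefore tend to zero
for each $r\ge1$. By van der Corput's lemma for bounded sequences in a Hilbert
space \cite[Chapter 7]{EW}, this implies that
$$
F_{k,s}(\cdot+z_l)=\frac1s\sum_{t=0}^{s-1}y_t\longrightarrow0
\quad\text{in }L^2(\mu).
$$
Let $(u,v)$ and $\xi$ be as in \eqref{e:conj}. By \eqref{e:shift}, we have
$F_{k,s}(u)v_l\xi\to0$. Hence, for every bounded Borel function $G$,
$$
\big\langle(G\overline{F_k})(u)\xi\,\big|\,v_l\xi\big\rangle
=\lim_{s\to\infty}\big\langle G(u)\xi\,\big|\,F_{k,s}(u)v_l\xi\big\rangle=0 .
$$
The functions $G\overline{F_k}$, $k\neq0$, span a dense subspace of $L^2(X,\mu)$.
So $\xi_1=\mathbf 1_X(u)\xi$ is orthogonal to $v_l\xi$ for every $l\ne0$.

It follows that the complex measure
$A\mapsto\langle\xi_1|\mathbf 1_A(v)\xi\rangle$ has Fourier coefficients
$\mu(X)\delta_{l,0}$. It is therefore equal to $\mu(X)\,dx$, and it vanishes on
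$X$. Thus $\xi_1$ is orthogonal to $\xi_2=\mathbf 1_X(v)\xi$. For $i=1,2$ we have
$\langle\xi|\xi_i\rangle=\|\xi_i\|^2=\mu(X)$, so
$$
2\mu(X)=\langle\xi|\xi_1+\xi_2\rangle\le\|\xi_1+\xi_2\|=\sqrt{2\mu(X)} .
$$
This gives $\mu(X)\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:generic}]
For almost every $\tau\in[0,1)$, both numbers $\pm\e^{-\lambda\tau}$ are generic.
Fix such a $\tau$, let $\mu\in\fM(\tau)$, and choose integers $n$ with
$T-n\to\tau$. Along a subsequence, $\Lambda^n/N$ converges to one of these two
numbers. By Propositions~\ref{p:nec} and \ref{p:generic}, $\nu=2\mu-dx$ belongs to
$\fM$.

Conversely, along a sequence of minimal periods of type $c$, \eqref{e:type} shows
that $T$ tends to $\tau_c=-\lambda^{-1}\log|c|$ modulo $1$. Hence
$\fS_c\subset\fM(\tau_c)$. The values $\tau_c$ provided by Lemma~\ref{l:period}(c)
are dense in $\R/\Z$, because $\log d\to\infty$ and $\log(d+2)-\log d\to0$. With
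Theorem~\ref{t:sing}, this proves the last assertion.

Finally, let $\tau$ and $\nu\in\fM$ be arbitrary, and choose types $c_j$ with
$\tau_{c_j}\to\tau$. The measure $\mu=\frac12(\nu+dx)$ lies in every $\fS_{c_j}$.
In the $j$-th sequence, pick $N_j\ge j$ so large that $T$ is within $1/j$ of
$\tau_{c_j}$ modulo $1$, and that the eigenstate of Theorem~\ref{t:class}(iv)
reproduces $\mu(e_k)$ within $1/j$ for all $|k|\le j$. These eigenstates show that
$\mu\in\fM(\tau)$.
\end{proof}

\section{Conclusion}

When the quantum period is minimal, the commutation relation \eqref{e:pair}
between observables one Ehrenfest time apart is the only constraint on the
semiclassical measures of a cat map. It is compatible with ergodic limits that
have no Lebesgue part and entropy arbitrarily close to $\lambda/2$. For almost
every limiting value of the Ehrenfest time modulo one, the same relation leaves
only the measures $\frac12(\nu+dx)$.

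We have not determined $\fM(\tau)$ for every $\tau$ in the exceptional null set,
and we do not know whether that set is countable. We also do not know whether an
ergodic semiclassical measure can have entropy exactly $\lambda/2$. The
eigenstates of Theorem~\ref{t:class} are selected by minimizing an operator, which
gives no control of their eigenvalues. Like those of \cite{FND}, they owe their
existence to the very large degeneracies of the spectrum. Our results therefore
do not decide the conjecture of \cite{Dy} for geodesic flows. They do show that a
proof of it must use some property that cat maps lack.

\section{Appendix: proof of Lemma \ref{l:dioph}}

(a) For $l\ne0$, the integer $l\wedge Ml=(\Lambda^{-1}-\Lambda)\,l_+\wedge l_-$ is
nonzero. Hence $|l_+|\,|l_-|\ge1/C$. Since $|l_\pm|\le C|l|$, we get
$|l_\pm|\ge1/(C|l|)$.

Now write $c\,l_+=m+y$, with $m\in\Z^2$ and $|y|=\dist(z_l,0)$. If $m=0$, then
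$|y|=|c|\,|l_+|\ge1/(C|l|)$. If $m\ne0$, then $|m|\le C|l|$ and $y_-=-m_-$, so
$$
C|y|\ge|m_-|\ge\frac1{C|m|}\ge\frac1{C|l|}.
$$

(b) There is a constant $A$ such that every parallelogram
$$
\{y\in\R^2:\ |y_+-y^0_+|\le r,\ |y_--y^0_-|\le r'\},\qquad rr'\ge A,
$$
contains a point of $\Z^2$. Indeed, a power of $M$ preserves $\Z^2$ and the
product $rr'$, and brings $r/r'$ into $[\e^{-\lambda},\e^{\lambda}]$. For large
$A$, the image then contains a unit square.

Let $x\in\R^2$ and $\rho\ge1$. By this fact there is $y\in x+\Z^2$ with
$|y_-|\le1/\rho$ and $|y_+|\le A\rho$. By the same fact there is $l\in\Z^2$ with
$|l_+-y_+/c|\le1/\rho$ and $|l_-|\le A\rho$. Then $|l|\le C_3\rho$ for a constant
$C_3$, and
$$
\dist(z_l,x)\le|c\,l_+-y|\le C/\rho .
$$
For $K\ge C_3$ we take $\rho=K/C_3$. For smaller $K$ the statement holds with
$l=0$, after enlarging $C$. \qed

\end{document}
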